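\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exam}[thm]{Example}
\newtheorem{note}[thm]{}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection\alph{equation}}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\ktimes{k^{\times}}
\def\calA{{\mathcal A}}
\def\calB{{\mathcal B}}
\def\calC{{\mathcal C}}
\def\calE{{\mathcal E}}
\def\calL{{\mathcal L}}
\def\calO{{\mathcal O}}
\def\calP{{\mathcal P}}
\def\calR{{\mathcal R}}
\def\bA{{\mathbf A}}
\def\bC{{\mathbf C}}
\def\bM{{\mathbf M}}
\def\bO{{\mathbf O}}
\def\wP{{\mathsf P}}
\def\wQ{{\mathsf Q}}
\def\mfrak{{\mathfrak m}}
\def\afrak{{\mathfrak a}}
\def\spec{\operatorname{Spec}}
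\def\prim{\operatorname{Prim}}
\def\pspec{\operatorname{PSpec}}
\def\pprim{\operatorname{PPrim}}
\def\sympcore{\operatorname{SympCr}}
\def\Max{\operatorname{Max}}
\def\Hom{\operatorname{Hom}}
\def\im{\operatorname{im}}

\begin{document}

\title[Quantum groups and quantum Schubert cells]{Semiclassical Limits of Quantum Groups and Quantum Schubert Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the quantized coordinate ring of a connected semisimple group, or a quantum Schubert cell algebra, over an algebraically closed field of characteristic zero, with $q$ not a root of unity. Multiparameter twists are allowed, provided that the parameters generate a torsionfree group. The linear isomorphism from $A$ to its semiclassical limit $R$ that matches the dual canonical bases is shown to carry the prime ideals of $A$ onto the Poisson prime ideals of $R$. The result is a homeomorphism of spectra, under which primitive ideals correspond to symplectic cores. This proves the Hodges--Levasseur conjecture that $\prim\calO_q(G)$ is homeomorphic to the space of symplectic leaves in $G$, and Goodearl's conjecture for quantum matrices of all sizes. The theorem of Goodearl and Letzter on quantum affine spaces is the case in which the basis consists of monomials.
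\end{abstract}

\maketitle

\section{Introduction}

We compare the Zariski topologies on the spectra of quantized coordinate rings with those on the Poisson spectra of their semiclassical limits, for semisimple groups and for Schubert cells.

\begin{note} {\bf History and context.}
The orbit method predicts that the primitive spectrum of a generic quantized coordinate ring $A$ is homeomorphic to the space of symplectic leaves of its semiclassical limit $R$. For $A=\calO_q(G)$, with $G$ a complex semisimple group, a bijection between these sets was found by Hodges and Levasseur \cite{HL1},\cite{HL2} in type A and by Joseph \cite{Jos} in general. Multiparameter versions were analyzed in \cite{HLT}, and Yakimov \cite{Yak3} made the bijection torus-equivariant. This work divides $\spec A$ into finitely many strata and determines the topology of each one, but it does not determine how the strata are glued. The assertion that a homeomorphism exists is known as the Hodges--Levasseur conjecture. Goodearl \cite[Conjecture 9.1]{Goo2} extended it to other generic quantized coordinate rings, with symplectic cores in place of leaves.

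Goodearl and Letzter \cite[Theorem 3.6]{GL2}, building on \cite{GL1} and \cite{OPS}, obtained such homeomorphisms for multiparameter quantum affine spaces whose parameters generate a torsionfree group. Their map is induced by the linear isomorphism $\Phi:A\to R$ that matches normalized monomials. Later, Brown and Goodearl \cite{BG2} developed a framework for the gluing of strata, which Fryer \cite{Fry} used to settle the case of $SL_3$, and Oh \cite{Oh} treated quantized Weyl algebras. A cluster-theoretic approach was announced in \cite{Zwi}, but the later works \cite{Yak3},\cite{BG2},\cite{Fry} regard the problem as open. To our knowledge, $SL_2$ and $SL_3$ were the only simply connected simple groups for which it had been solved.
\end{note}

\begin{note} {\bf Results of this paper.}
We show that the theorem of Goodearl and Letzter holds, in the same form and under the same hypothesis of torsionfreeness, for $\calO_q(G)$ with $G$ any connected semisimple group, for all quantum Schubert cell algebras of finite type, and for the multiparameter twists of both (Theorems \ref{groupthm} and \ref{cellthm}). Monomials are replaced by the dual canonical basis, and $P\mapsto\Phi^{-1}(P)$ is then a torus-equivariant homeomorphism from the Poisson prime spectrum of $R$ onto $\spec A$. In the untwisted case the only restriction on $q$ is that it not be a root of unity. Quantum matrices and quantum affine spaces are among the Schubert cell algebras. It also follows that $\prim A$ is a topological quotient of the classical variety, as asked in \cite{GL1}, and that every primitive ideal is spanned by basis elements and binomials in them.

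We do not treat arbitrary quantum nilpotent algebras, for which we have no suitable basis. Also, the particular equivariant bijection of \cite{Yak3} depends on a normalization of quantum minors, which we have not compared with ours.
\end{note}

\begin{note} {\bf Method.}
The strata are governed by the centers of certain localizations. We prove that each center is spanned by elements which permute the dual canonical basis, with no powers of $q$. Every prime ideal is then described by formulas in which $q$ does not appear, and the gluing never has to be computed. The multiplicative behavior of dual canonical bases with respect to extremal minors goes back, for unipotent groups and cells, to Caldero \cite{Cal}, Kimura \cite{Kim}, and Kimura and Oya \cite{KO}; see Qin \cite{Qin} for related bases on double Bruhat cells. The induction in Section 5 follows the pattern of Deodhar's decomposition \cite{Deo} and of its quantum analog in \cite{GeY}.

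Section 2 sets up based algebras and their semiclassical limits, and Section 3 gives a criterion for $\Phi$ to induce homeomorphisms. The criterion is verified for groups in Section 4 and for Schubert cells in Section 5.
\end{note}

\begin{note}
For an affine Poisson algebra $R$, let $\pspec R$ be the space of prime Poisson ideals. The largest Poisson ideal inside $\mfrak\in\Max R$ is denoted $\calP(\mfrak)$, and these ideals form the subspace $\pprim R$. The fibers $\calC(\mfrak)$ of the map $\calP$ are the \emph{symplectic cores} \cite{BGo}. They form a space $\sympcore\Max R$ with the quotient Zariski topology.
\end{note}

\section{Construction of the Semiclassical Limit}

\begin{setup}\label{setup} The following assumptions are in force throughout.

(i) $k$ is an algebraically closed field of characteristic zero, and $\calA=\Z[t^{\pm1}]$.

(ii) $X$ is a free abelian group of finite rank, $H=\Hom(X,\ktimes)$, and $c:X\times X\to\ktimes$ is an alternating bicharacter. Gradings are by $X$, and $|a|$ denotes the degree of a homogeneous element $a$.

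(iii) $\tau\in\ktimes$ is not a root of unity, $q=\tau^2$, and the group $\Lambda=\langle\tau,\im c\rangle$ is torsionfree.

(iv) $\varphi:\Lambda\to(k,+)$ is an injective homomorphism.
\end{setup}

In Sections 4 and 5 the quantum algebras depend, up to isomorphism, only on $q$ and $c^2$. If $\langle q,\im c^2\rangle$ is torsionfree, then (iii) can be arranged by choosing square roots of a basis for this group. When $c=1$, any $q$ that is not a root of unity is allowed.

\begin{note}\label{based}
(i) A \emph{based algebra} is a graded $\calA$-algebra $\bA$ with a homogeneous $\calA$-basis $\calB\ni1$ such that the additive map $\iota:t^nb\mapsto t^{-n}b$ $(b\in\calB)$ is an anti-automorphism. We write $X(\bA)$ for the group generated by the degrees occurring in $\bA$.

(ii) Setting $t=\tau$ or $t=1$ gives two $k$-algebras with basis $\calB$, the \emph{quantum} and \emph{classical fibers} of $\bA$. Because of $\iota$, the classical fiber is commutative. It carries the Poisson bracket $\{a,b\}_0=\frac{ab-ba}{t-1}\big|_{t=1}$.

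(iii) A submodule of $\bA$ is \emph{based} if it is spanned by a subset of $\calB$. A based one-sided ideal is $\iota$-stable, hence two-sided, and the quotient by a proper based ideal is a based algebra. We often \emph{test at $t=1$}: an inclusion of based submodules holds if it holds in the classical fiber, and two members of $\calB$ that become proportional there are equal.
\end{note}

\begin{note}\label{AR}
Let $A$ be the quantum fiber of $\bA$ with the twisted product $a\cdot b=c(|a|,|b|)ab$. Let $R$ be the classical fiber with the bracket
\[ \{a,b\}=\varphi(\tau)\{a,b\}_0+2\varphi\bigl(c(|a|,|b|)\bigr)ab. \]
Let $\Phi:A\to R$ be the $k$-linear isomorphism that is the identity on $\calB$. It commutes with the action of $H$.

The construction of \cite[\S2]{GL2} exhibits $R$ as a semiclassical limit of $A$. Take a basis $\lambda_1,\dots,\lambda_m$ for $\Lambda$ and polynomials $f_i\in k[r]$ with $f_i(1)=1$, $f_i(q)=\lambda_i$, and $f_i'(1)=\varphi(\lambda_i)$. Let $\lambda\mapsto\tilde\lambda$ be the homomorphism on $\Lambda$ sending $\lambda_i$ to $f_i$. Extend scalars in $\bA$ to $k[r][f_1^{-1},\dots,f_m^{-1}]$ by $t\mapsto\tilde\tau$, and twist the product by $\tilde c$. The resulting flat family specializes to $A$ at $r=q$, and its semiclassical limit at $r=1$ is $R$.
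\end{note}

\begin{note}\label{shift}
Call $e\in\calB$ a \emph{shift} if there are a homomorphism $\chi_e:X(\bA)\to\Z$ and an injection $b\mapsto e\star b$ of $\calB$ into itself such that $eb=t^{\chi_e(|b|)}\,e\star b$ for all $b\in\calB$. Applying $\iota$ gives $be=t^{-\chi_e(|b|)}\,e\star b$. For $\gamma\in X(\bA)$, set
\[ \kappa_e(\gamma)=\tau^{\chi_e(\gamma)}c(|e|,\gamma)\in\Lambda. \]
The definitions then give
\begin{equation}\label{kappa}
\begin{aligned}
e\cdot b&=\kappa_e(|b|)\,e\star b, & b\cdot e&=\kappa_e(|b|)^{-1}e\star b &&\text{in } A,\\
eb&=e\star b, & \{e,b\}&=2\varphi\bigl(\kappa_e(|b|)\bigr)\,e\star b &&\text{in } R.
\end{aligned}
\end{equation}
\end{note}

\begin{lem}\label{localize}
The shifts form a commutative monoid under $\star$. If $\calE$ is a submonoid, then $\bA[\calE^{-1}]$ is a based algebra with basis
\[ \{t^{\chi_e(|b|)}e^{-1}b\mid e\in\calE,\ b\in\calB\}. \]
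The shifts of $\bA$, and the inverses of the members of $\calE$, are shifts of $\bA[\calE^{-1}]$.
\end{lem}

\begin{proof}
For shifts $e$ and $f$, the two expressions for $ef$ show that $e\star f=f\star e$ and $\chi_e(|f|)=-\chi_f(|e|)$. Moreover,
\[ (e\star f)b=t^{-\chi_e(|f|)}efb=t^{\chi_e(|b|)+\chi_f(|b|)}\,e\star(f\star b), \]
which proves the first assertion. Shifts are regular and normal, so the localization exists and $\iota$ extends to it. The element $t^{\chi_e(|b|)}e^{-1}b$ is fixed by $\iota$, and it is unchanged when $(e,b)$ is replaced by $(f\star e,f\star b)$ with $f\in\calE$. For fixed $e$, these elements form a basis of $e^{-1}\bA$. Hence together they form a basis of $\bA[\calE^{-1}]$. The last assertion follows by multiplying them by $f$ or $f^{-1}$.
\end{proof}

\begin{note}\label{rescale}
Dual canonical bases need a rescaling to fit (\ref{based}). Suppose that $\bA$ has a homogeneous basis $\calB^0\ni1$, and that the involution $\overline{t^nb}=t^{-n}b$ $(b\in\calB^0)$ satisfies
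\begin{equation}\label{bar}
\overline{ab}=t^{2\langle|a|,|b|\rangle}\,\bar b\,\bar a
\end{equation}
for an even symmetric form $\langle-,-\rangle$ on $X$. Then $\iota(a)=t^{-\langle|a|,|a|\rangle}\bar a$ is an anti-automorphism fixing the elements $\tilde b=t^{-\langle|b|,|b|\rangle/2}b$. We take these as $\calB$. A relation $b_1b_2=b_3$ in $\calB^0$ becomes $\tilde b_1\tilde b_2=t^{\langle|b_1|,|b_2|\rangle}\tilde b_3$.
\end{note}

\section{The Homeomorphisms}

Retain the notation of Section 2. An \emph{ideal} of a classical fiber will always mean a Poisson ideal. We use the standard facts that a graded-prime ideal is prime (as $X$ is torsionfree), and that in a noetherian algebra the primes minimal over a graded ideal, or over a Poisson ideal, are again graded, or Poisson.

\begin{note}\label{strat}
(i) A nonzero homogeneous element $\zeta$ of a fiber of a based algebra $\bA$ is \emph{semicentral} if, for all homogeneous $a$,
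\[ \zeta a=\theta(|a|)\,a\zeta\quad\text{(quantum fiber)},\qquad \{\zeta,a\}_0=\theta(|a|)\,\zeta a\quad\text{(classical fiber)}, \]
where $\theta$ is a homomorphism from $X(\bA)$ to $\ktimes$ or $(k,+)$, respectively. Shifts are semicentral in both fibers.

(ii) Suppose given finitely many based ideals $J_y$ of $\bA$, and for each $y$ a monoid $\calE_y$ of shifts of $\bA/J_y$. Set $\bA_y=(\bA/J_y)[\calE_y^{-1}]$. We say that $\bA$ is \emph{stratified} by these data if the following hold.
\begin{enumerate}
\item[(S1)] Each fiber of $\bA$ is affine and noetherian, and its graded prime ideals are exactly the images of the $J_y$.
\item[(S2)] If $J_{y'}\supsetneq J_y$, then $J_{y'}/J_y$ meets $\calE_y$.
\item[(S3)] In each fiber of $\bA_y$, every semicentral element is a scalar multiple of a shift of $\bA_y$.
\end{enumerate}
\end{note}

\begin{lem}\label{simple}
Assume {\rm(S1)} and {\rm(S2)}. Then the fibers of $\bA_y$ have no proper nonzero graded ideals. In particular, their semicentral elements are units.
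\end{lem}

\begin{proof}
A prime minimal over a proper nonzero graded ideal would contract to some $J_{y'}\supsetneq J_y$ missing $\calE_y$. For the second assertion, note that a semicentral element $\zeta$ of a fiber $S$ generates the graded ideal $\zeta S=S\zeta$.
\end{proof}

The next lemma is well known (cf.~\cite[II.3]{BG1}, \cite[\S4]{Goo1}).

\begin{lem}\label{density}
Let $S$ be a graded algebra, or graded Poisson algebra, with no proper nonzero graded (Poisson) ideals, and let $Z$ be its (Poisson) center. Then $\afrak\mapsto\afrak S$ is a bijection from the ideals of $Z$ to the (Poisson) ideals of $S$, with inverse $I\mapsto I\cap Z$.
\end{lem}

\begin{proof}
Consider the ring of operators on $S$ generated by the left and right multiplications, together with the maps $\{a,-\}$ in the Poisson case. Over this ring $S$ is a graded-simple module, with graded endomorphism ring $Z$. So $Z$ is a graded field, and $S$ has a homogeneous $Z$-basis containing $1$. Given finitely many basis elements, the graded density theorem provides an operator sending any one of them to $1$ and the others to $0$. Hence the coefficients of each element of an ideal $I$ lie in $I\cap Z$.
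\end{proof}

\begin{thm}\label{mainthm}
Let $\bA$ be a stratified based algebra, and let $A$, $R$, $\Phi$ be as in {\rm(\ref{AR})}. Then $P\mapsto\Phi^{-1}(P)$ is an $H$-equivariant homeomorphism
\[ \pspec R\longrightarrow\spec A. \]
If $A$ satisfies the Nullstellensatz, it restricts to a homeomorphism $\pprim R\to\prim A$.
\end{thm}

\begin{proof}
Twisting changes neither the graded one-sided ideals nor the products of graded ideals. So $A$ is graded-noetherian, hence noetherian \cite[\S5.4]{NvO}, and its graded primes are the images of the $J_y$. The same is true of the graded Poisson primes of $R$, because $\varphi(\tau)\ne0$.

Apply (\ref{AR}) to $\bA_y$ to obtain $A_y$ and $R_y$. These are the localizations of $A/J_y$ and $R/J_y$ at $\calE_y$. We identify both with the vector space $V$ spanned by the basis of $\bA_y$; this identification is compatible with $\Phi$.

The center of $A_y$ and the Poisson center of $R_y$ are graded, and their nonzero homogeneous elements are semicentral in the corresponding fibers. By (S3), both centers are spanned by shifts. By (\ref{kappa}), a shift $z$ is central in $A_y$ if and only if $\kappa_z^2=1$, and it is Poisson central in $R_y$ if and only if $\varphi\kappa_z=0$. Since $\Lambda$ is torsionfree and $\varphi$ is injective, each condition says that $\kappa_z=1$. Let $L_y$ be the set of such shifts. By (\ref{kappa}) again, multiplication by $z\in L_y$ is the operator $b\mapsto z\star b$ in both algebras. Thus the two centers are the same algebra $Z=kL_y$, and they act on $V$ in the same way.

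By Lemmas \ref{simple} and \ref{density}, the ideals of $A_y$ and the Poisson ideals of $R_y$ are therefore the same subspaces $\afrak V$, for ideals $\afrak$ of $Z$. In both algebras $(\afrak V)(\afrak'V)=\afrak\afrak'V$. So $\afrak V$ is prime in $A_y$ if and only if $\afrak$ is prime. The same holds in $R_y$, since the primes minimal over $\afrak V$ are Poisson.

The largest graded ideal inside a prime $P$ of $A$ is some $J_y$, and then $P/J_y$ misses $\calE_y$. Hence the primes of $A$ are exactly the preimages, under the maps $A\to A_y=V$, of the subspaces $\afrak V$ with $\afrak$ prime. Likewise, the Poisson primes of $R$ are exactly the preimages of these subspaces under the maps $R\to R_y=V$. Therefore $\Phi$ carries $\spec A$ onto $\pspec R$. In either space, the closure of a set of points consists of the points containing their intersection. As $\Phi$ preserves intersections and inclusions, it induces a homeomorphism.

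Finally, $A$ and $R$ have only finitely many $H$-stable (Poisson) primes. By the Dixmier--Moeglin equivalences \cite[Theorem II.8.4]{BG1} and \cite[Theorem 4.3]{Goo1}, $\prim A$ and $\pprim R$ consist of the locally closed points of the two spectra. Equivalently, they consist of the points for which $\afrak$ is maximal.
\end{proof}

\begin{cor}\label{maincor}
Let $\bA$ be stratified, and assume that $A$ satisfies the Nullstellensatz.

{\rm(i)} The rule $\calC(\mfrak)\mapsto\Phi^{-1}(\calP(\mfrak))$ is a homeomorphism
\[ \sympcore\Max R\longrightarrow\prim A. \]
In particular, $\prim A$ is a topological quotient of $\Max R$.

{\rm(ii)} Each $L_y$ is a group, and the primitive ideals of $A$ are indexed by the pairs $(y,\theta)$ with $\theta\in\Hom(L_y,\ktimes)$. The ideal indexed by $(y,\theta)$ is spanned by $\calB\cap J_y$ and the binomials $b'-\theta(z)b$, where $b,b'\in\calB\setminus J_y$, $z\in L_y$, and $b'=z\star b$ in $\bA_y$.
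\end{cor}

\begin{proof}
(i) By \cite[Theorem 4.1(b)]{Goo1}, the map $\calP:\Max R\to\pprim R$ is a topological quotient map. Now apply Theorem \ref{mainthm}.

(ii) A shift $z$ of $\bA_y$ is a unit at $t=1$, so $z\star-$ is bijective. Hence $L_y$ is a group. It is finitely generated because $Z$ is noetherian, and it acts freely on the basis of $V$ because $R_y$ is a domain. If $\afrak$ is the maximal ideal of $Z$ given by $\theta$, then $\sum_bf_bb$ lies in $\afrak V$ if and only if $\sum_z\theta(z)f_{z\star b}=0$ for every $b$. The description follows.
\end{proof}

\section{Quantum Semisimple Groups}

\begin{note}\label{canon}
Let $G$ be a connected semisimple group over $k$, simply connected until (\ref{isogeny}). Fix opposite Borel subgroups $B^\pm=TN^\pm$. Write $W$, $\wP$, $\wP^+$, $\wQ$ for the Weyl group, weight lattice, dominant weights and root lattice, $\alpha_i$ and $\omega_i$ for the simple roots and fundamental weights, and $\rho=\sum_i\omega_i$. The invariant form $(-,-)$ gives the short roots squared length $2$. When a cited source assumes $G$ simple, we apply it to the simple factors and take tensor products.

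We follow \cite{Lus1}, with $v=t^2$ and
\[ \Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i. \]
The algebras $U^\pm$ and $\dot U$, and all modules, are taken in their divided power forms over $\calA$. For $\nu\in\wP$, let $V(\nu)$ be the simple module having $\nu$ as an extremal weight, let $\eta_\nu$ be its canonical basis vector of weight $\nu$, and let $\eta_\nu^*$ be the dual basis vector. Set $V^\pm(\nu)=U^\pm\eta_\nu$. For $\mu,\lambda\in\wP^+$, set $M(\mu,\lambda)=V(-\mu)\otimes V(\lambda)$. We use three facts about canonical bases.

(i) \cite[24.2.1, 24.3.3]{Lus1} The module $M(\mu,\lambda)$ has an involution $\Psi=\Theta\circ(\bar{\ }\otimes\bar{\ })$, where $\Theta$ lies in a completion of $U^-\otimes U^+$. Let $\calL$ be the $\Z[v^{-1}]$-span of the tensors $m\otimes m'$ of canonical basis vectors. There is a unique $\Psi$-fixed vector $m\diamond m'$ in $m\otimes m'+v^{-1}\calL$, and these vectors form a basis. A $\Psi$-stable submodule spanned by some of the $m\otimes m'$ is also spanned by the corresponding $m\diamond m'$.

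(ii) \cite[25.2.1]{Lus1} The map $\dot U\to M(\mu,\lambda)$, $x\mapsto x(\eta_{-\mu}\otimes\eta_\lambda)$, sends the canonical basis elements that it does not kill bijectively onto the $\diamond$-basis. Each canonical basis element survives for some $\mu,\lambda$.

(iii) \cite[Proposition 8.2.2]{Kas} As $b$ runs through the canonical basis of $\dot U$, the nonzero vectors $b\eta_\nu$ are distinct members of the canonical basis of $V(\nu)$. In particular, this holds as $b$ runs through the canonical basis of $U^+$ or of $U^-$. So $V^\pm(\nu)$ is spanned by canonical basis vectors.
\end{note}

If $\nu$ and $\nu'$ lie in a common closed Weyl chamber, then $\eta_{\nu+\nu'}\mapsto\eta_\nu\otimes\eta_{\nu'}$ embeds $V(\nu+\nu')$ in $V(\nu)\otimes V(\nu')$, and it embeds $V^\pm(\nu+\nu')$ in $V^\pm(\nu)\otimes V^\pm(\nu')$. We write $\phi\phi'$ for the restriction of a functional $\phi\otimes\phi'$ to $V(\nu+\nu')$.

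\begin{lem}\label{pi}
For such $\nu$ and $\nu'$, there are $U^\pm$-linear maps
\[ \pi^\pm:V^\pm(\nu+\nu')\longrightarrow V^\pm(\nu),\qquad x\eta_{\nu+\nu'}\longmapsto x\eta_\nu. \]
They send the canonical basis vectors that they do not kill bijectively onto the canonical basis of $V^\pm(\nu)$. For $\phi\in V(\nu)^*$, the product $\phi\,\eta_{\nu'}^*$ restricts to $\phi\circ\pi^+$ on $V^+(\nu+\nu')$, and $\eta_{\nu'}^*\,\phi$ restricts to $\phi\circ\pi^-$ on $V^-(\nu+\nu')$.
\end{lem}

\begin{proof}
For $x\in U^+$, the part of $\Delta(x)$ whose second factor has weight zero is $x\otimes1$. For $x\in U^-$, the part whose first factor has weight zero is $1\otimes x$. So we may take $\pi^+=1\otimes\eta^*_{\nu'}$ and $\pi^-=\eta^*_{\nu'}\otimes1$. The assertion about bases follows from (\ref{canon}iii).
\end{proof}

\begin{note}\label{O}
Let $\bO$ be the $\calA$-span of the basis $\calB^0$ dual to the canonical basis of $\dot U$. This is an algebra whose fibers are $\calO_q(G)$ and $\calO(G)$ \cite{Lus2}, and $\{-,-\}_0$ is a nonzero multiple of the standard Poisson bracket. By (\ref{canon}ii), $\bO$ is the union of the submodules
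\[ M(\mu,\lambda)^*=M(\mu,0)^*M(0,\lambda)^*, \]
and $\calB^0\cap M(\mu,\lambda)^*$ is the basis dual to the $\diamond$-basis.

Grade $\bO$ by $X=\{(\alpha,\beta)\in\wP^2\mid\alpha-\beta\in\wQ\}$, where a matrix coefficient from weight $\beta$ to weight $\alpha$ has degree $(\alpha,\beta)$. Let $\Pi$ act on a tensor of weight vectors of weights $\beta,\beta'$ as $v^{(\beta,\beta')}$. A check on generators gives $\Delta^{\rm op}=\Pi\bar\Delta\Pi^{-1}$, where $\bar\Delta$ is the bar-conjugate of $\Delta$. Hence (\ref{bar}) holds for the even form
\[ \langle(\alpha,\beta),(\alpha',\beta')\rangle=(\beta,\beta')-(\alpha,\alpha'). \]
We make $\bO$ a based algebra by (\ref{rescale}).

For $y=(w_+,w_-)\in W\times W$, set $J_y=J^++J^-$, where
\[ J^+=\sum_{\mu,\lambda}\bigl(V(-\mu)\otimes V^+(w_+\lambda)\bigr)^\perp,\qquad J^-=\sum_{\mu,\lambda}\bigl(V^-(-w_-\mu)\otimes V(\lambda)\bigr)^\perp, \]
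with annihilators taken in $M(\mu,\lambda)^*$. Also set
\[ e^+_\lambda=\eta^*_{w_+\lambda}\in M(0,\lambda)^*,\qquad e^-_\mu=\eta^*_{-w_-\mu}\in M(\mu,0)^*. \]
These belong to $\calB$. Let $G^y=B^+w_+B^+\cap B^-w_-B^-$.
\end{note}

\begin{prop}\label{groupshifts}
The submodule $J_y$ is a based ideal, which specializes at $t=1$ to the prime ideal of the closure of $G^y$. The $e^\pm_\lambda$ are shifts of $\bO/J_y$.
\end{prop}

\begin{proof}
The second leg of $\Theta$ lies in $U^+$, so $V(-\mu)\otimes V^+(w_+\lambda)$ is $\Psi$-stable. By (\ref{canon}i) it is spanned by $\diamond$-vectors, and so $J^+$ is based. The sum $I$ of the annihilators $V^+(w_+\lambda)^\perp\subseteq M(0,\lambda)^*$ is an ideal of the algebra $\bigoplus_\lambda M(0,\lambda)^*$. Therefore $J^+=\sum_\mu M(\mu,0)^*I=\bO I$ is a based left ideal, hence an ideal. Symmetrically, $J^-$ is a based ideal.

At $t=1$, the generators of $J^\pm$ are the sections defining the Schubert varieties of $w_\pm$ in $G/B^\pm$. The map $G\to G/B^+\times G/B^-$ is smooth, with open image and connected fibers. So $J_y$ defines the preimage of the product of these Schubert varieties, which is reduced and irreducible. This preimage is the closure of $G^y$, and within it $G^y$ is the locus where $e^-_\rho e^+_\rho\ne0$.

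Now consider the map
\[ 1\otimes\pi^+:V(-\mu)\otimes V^+(w_+(\lambda+\lambda'))\longrightarrow V(-\mu)\otimes V^+(w_+\lambda). \]
It commutes with $\Theta$ because $\pi^+$ is $U^+$-linear, and with the bar maps by Lemma \ref{pi}. Hence it commutes with $\Psi$. By uniqueness in (\ref{canon}i), it sends $m\diamond m'$ to $m\diamond\pi^+(m')$, or to $0$ if $\pi^+(m')=0$. Thus each $\diamond$-vector of the target has exactly one $\diamond$-vector as a preimage, and the transposed map sends dual basis vectors to dual basis vectors. By Lemma \ref{pi}, the transposed map is right multiplication by $e^+_{\lambda'}$, modulo $J^+$.

After the rescaling (\ref{rescale}), we conclude that for each $b\in\calB\setminus J_y$ there is $b'\in\calB$ with
\[ b\,e^+_{\lambda'}\equiv t^{\langle|b|,|e^+_{\lambda'}|\rangle}b'\pmod{J_y}. \]
At $t=1$, the algebra $\bO/J_y$ is a domain in which $e^+_{\lambda'}\ne0$. So $b'\notin J_y$, and $b\mapsto b'$ is injective. Applying $\iota$ shows that $e^+_{\lambda'}$ is a shift. The same argument with $\pi^-\otimes1$, whose transpose is left multiplication by $e^-_{\mu'}$, completes the proof.
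\end{proof}

Let $\calE_y$ be the monoid generated by the $e^\pm_\lambda$.

\begin{prop}\label{groupstrat}
The pairs $(J_y,\calE_y)$ stratify $\bO$. Moreover, each fiber of $\bO_y$ is a domain whose units are scalar multiples of shifts.
\end{prop}

\begin{proof}
(S1) In the quantum fiber, the $J_y$ are Joseph's ideals. That they are exactly the graded primes of the affine noetherian algebra $\calO_q(G)$ is due to Joseph and to Hodges, Levasseur and Toro \cite{Jos},\cite{HLT}; see \cite[\S2]{Yak3} for arbitrary base fields and $q$ not a root of unity. Classically, over $\C$ the cells $G^y$ are the torus orbits of symplectic leaves \cite{HL1},\cite{KZ}. Thus the Hamiltonian and torus vector fields span the tangent spaces of each $G^y$. This statement is defined over $\Q$, and so it holds over $k$. The variety of a graded Poisson prime is tangent to these vector fields and lies generically in one cell, so it is the closure of that cell.

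(S2) If $J_{y'}\supsetneq J_y$, then $G^{y'}$ lies in the boundary of $G^y$. Testing at $t=1$ gives $e^-_\rho\star e^+_\rho\in J_{y'}/J_y$.

(S3) By Lemma \ref{simple}, it suffices to prove the final assertion. The classical fiber of $\bO_y$ is $\calO(G^y)$; its units modulo scalars do not depend on the algebraically closed field, so we may compute them over $\C$. There it is an upper cluster algebra \cite[Theorem 2.10]{BFZ}. The quantum fiber is an upper quantum cluster algebra \cite[Main Theorem]{GY2}. In both cases the exchange matrix has full rank, and the frozen variables are scalar multiples of the extremal matrix coefficients
\[ \Delta_{w_+\omega_i,\,\omega_i}\qquad\text{and}\qquad\Delta_{\omega_i,\,w_-^{-1}\omega_i}. \]

We argue as in \cite{GLS}. The fiber lies in the (quantum) torus of every seed. So it is a domain, and any unit is a scalar multiple of a Laurent monomial in the initial cluster. A mutable variable becomes a sum of two distinct monomials in the torus of the adjacent seed, where it is not invertible. Hence only frozen variables occur in a unit.

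The first kind of frozen variable is $e^+_{\omega_i}$. The second kind lies in $\calB$, by (\ref{canon}iii). At $g=n_1\dot w_-hn_2\in G^y$, with $n_1,n_2\in N^-$ and $h\in T$, its value is $\pm h^{w_-^{-1}\omega_i}$, whereas $e^-_\mu(g)=\pm h^{-\mu}$. Testing at $t=1$ in $\bO_y$ shows that it lies in the group of shifts generated by the $e^-_\mu$.
\end{proof}

\begin{note}\label{isogeny}
Let $G'$ be the quotient of $G$ by a central subgroup, with character lattice $\wP'\subseteq\wP$. The degrees in $\wP'\times\wP'$ span a based subalgebra $\bO'$, with fibers $\calO_q(G')$ and $\calO(G')$. We claim that the pairs $(J_y\cap\bO',\calE_y\cap\bO')$ stratify $\bO'$. Every element of $\calE_y$ has a power in $\bO'$. This gives (S2) and shows that $\bO'_y$ is the part of $\bO_y$ with degrees in $\wP'\times\wP'$. Given (S1), condition (S3) then follows from Lemma \ref{simple} and the description of units in Proposition \ref{groupstrat}.

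The fibers of $\bO'$ are affine and noetherian, being rings of invariants of a finite group. The classical part of (S1) is proved as before. For the quantum part, let $S'\subseteq S$ be the two quantum fibers. Since $1\in M(\mu,0)^*M(0,\mu)^*$ for all $\mu$, the algebra $S$ is strongly graded by $\wP/\wP'$, with identity component $S'$. Let $P$ be a graded prime of $S'$, and set $P^g=S_gPS_{-g}$ for $g\in\wP/\wP'$. Then $S\cdot\bigcap_gP^g$ is the largest graded ideal of $S$ whose intersection with $S'$ lies in $P$. It is therefore prime, and so it equals some $J_y$. Now $J_y\cap S'=\bigcap_gP^g$ is completely prime and is stable under $I\mapsto S_gIS_{-g}$. Hence it equals $P$.
\end{note}

\begin{thm}\label{groupthm}
Let $G$ be any connected semisimple group over $k$, let $A$ be the twist of $\calO_q(G)$ by $c$ as in {\rm(\ref{setup})}, and let $R=\calO(G)$ be its semiclassical limit {\rm(\ref{AR})}. Let $\Phi:A\to R$ match the rescaled dual canonical bases. Then $P\mapsto\Phi^{-1}(P)$ gives $T\times T$-equivariant homeomorphisms
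\[ \pspec R\longrightarrow\spec A,\qquad \sympcore G\cong\pprim R\longrightarrow\prim A. \]
In particular, for $k=\C$ and any $q\in\C^\times$ that is not a root of unity, $\prim\calO_q(G)$ is equivariantly homeomorphic to the space of symplectic leaves of the standard Poisson structure on $G$.
\end{thm}

\begin{proof}
The algebra $A$ is generated by finitely many homogeneous matrix coefficients satisfying the $R$-matrix relations, whose shape is unaffected by twisting. These relations give a filtration whose associated graded algebra is a factor of a quantum affine space, and so $A$ satisfies the Nullstellensatz \cite[I.8, II.7]{BG1}. Apply Proposition \ref{groupstrat}, (\ref{isogeny}), Theorem \ref{mainthm} and Corollary \ref{maincor}. When $k=\C$ and $c=1$, the symplectic leaves are Zariski locally closed \cite{HL1},\cite{KZ}, and so they coincide with the symplectic cores \cite[Proposition 3.6]{BGo}.
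\end{proof}

\section{Quantum Schubert Cells}

Retain the notation of (\ref{canon}), and now take $X=\wQ$.

\begin{note}\label{cell}
(i) Give the graded dual of $U^+$ the product dual to Lusztig's twisted coproduct, and the basis dual to the canonical basis. By \cite[1.2.11]{Lus1}, (\ref{bar}) holds with $\langle-,-\rangle=-(-,-)$. We obtain a based algebra by (\ref{rescale}), with classical fiber $\calO(N^+)$.

Fix $w\in W$. For $\lambda\in\wP^+$ and $\phi\in V(\lambda)^*$, define $D^w_\phi$ on $U^+$ by $x\mapsto\phi(x\eta_{w\lambda})$. The coproduct formula gives
\begin{equation}\label{Dprod}
D^w_\phi D^w_{\phi'}=v^{-(w\lambda,\,|D^w_{\phi'}|)}D^w_{\phi\phi'}.
\end{equation}
By (\ref{canon}iii), $\phi\mapsto D^w_\phi$ sends dual canonical basis vectors to dual canonical basis elements or to $0$. So the $D^w_\phi$ span a based subalgebra $\bA[w]$, with basis $\calB[w]$. Its quantum fiber is, up to an isomorphism or anti-isomorphism, the \emph{quantum Schubert cell algebra} $U^\pm_q[w]$ of De Concini, Kac and Procesi (see \cite{Yak1}, \cite[\S2]{Yak3}, \cite{KO}). Its classical fiber is the coordinate ring of $C_w=B^+wB^+/B^+$, with the standard Poisson structure.

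(ii) Suppose that $w=w's>w'$ with $s=s_i$. Let $\beta=w'\alpha_i$, and let $x\in\calB[w]$ be the rescaling of $D^w_\phi$ for $\phi=\eta^*_{w'\omega_i}$; this is the last dual root vector. Kimura's theorem on dual PBW bases \cite[Theorems 4.25, 4.27, 4.29]{Kim}, applied to $w$ and $w'$, says the following. We have $\calB[w']\subseteq\calB[w]$ and
\[ \bA[w]=\bA[w'][x;\sigma,\delta],\qquad\sigma(a)=t^{2(\beta,|a|)}a. \]
Set $[b'x^n]=t^{n(\beta,|b'|)}b'x^n$ for $b'\in\calB[w']$ and $n\ge0$. These elements form a basis of $\Z[t^{-1}]\calB[w]$ over $\Z[t^{-1}]$, and this basis is congruent to $\calB[w]$ modulo $t^{-1}$.

If $b\in\calB[w]$ is congruent to $[b'x^n]$, then $b-[b'x^n]$ has degree less than $n$ in $x$. Indeed, $\iota$ fixes each $[b''x^m]$ modulo terms of lower degree in $x$. So the coefficients of the terms of top degree in $b$ are $\iota$-fixed elements of $\Z[t^{-1}]$, and hence they are constants.
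\end{note}

\begin{note}\label{richardson}
For $u\le w$, let $J_{u,w}$ be the span of the $D^w_\phi$ with $\phi\in V^-(u\lambda)^\perp$ and $\lambda\in\wP^+$. By (\ref{canon}iii) and (\ref{Dprod}), this is a based ideal of $\bA[w]$. At $t=1$ it defines the intersection of $C_w$ with the opposite Schubert variety $X^u$. This intersection is reduced and irreducible \cite[\S1.3]{Bri}, and it is the closure in $C_w$ of
\[ \calR_{u,w}=C_w\cap B^-uB^+/B^+. \]

Let $d^{u,w}_\lambda\in\calB[w]$ be the rescaling of $D^w_\phi$ for $\phi=\eta^*_{u\lambda}$. Within $C_w\cap X^u$, the set $\calR_{u,w}$ is the locus where $d^{u,w}_\rho\ne0$. By Lemma \ref{pi} for $\pi^-$, together with (\ref{Dprod}) and (\ref{rescale}), the product of $d^{u,w}_\lambda$ with $b\in\calB[w]$ is congruent modulo $J_{u,w}$ to $0$ or to a basis element times a power of $t$, the exponent being linear in $|b|$. Since $\bA[w]/J_{u,w}$ is a domain at $t=1$, it follows as in Proposition \ref{groupshifts} that the $d^{u,w}_\lambda$ are shifts of $\bA[w]/J_{u,w}$. They form a monoid $\calE_{u,w}$. Write $\bA_{u,w}$ for the corresponding localization, and extend $\lambda\mapsto d^{u,w}_\lambda$ multiplicatively to $\wP$.

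The ideals $J_{u,w}$, for $u\le w$, are exactly the graded primes of the quantum fiber of $\bA[w]$. This is Yakimov's theorem \cite{Yak1}, based on work of Gorelik; see \cite[Theorem 3.1]{Yak2} for arbitrary base fields and $q$ not a root of unity. The $\calR_{u,w}$ are the torus orbits of symplectic leaves in $C_w$ \cite{GY1}. Thus (S1) and (S2) follow as in Proposition \ref{groupstrat}.

Condition (S3) requires more work, because the $d^{u,w}_\lambda$ need not generate the center. For instance, in type $B_2$ with $\alpha_2$ short, take $u=s_1$ and $w=s_2s_1s_2$. Then $\bA_{u,w}$ is a commutative Laurent polynomial ring in two dual root vectors $x_1$, $x_3$, whereas the $d^{u,w}_\lambda$ are the monomials in $x_1^2$ and $x_1x_3$.
\end{note}

\begin{note}\label{geometry}
Let $w=w's$ be as in (\ref{cell}ii). The inclusion $\bA[w']\subseteq\bA[w]$ corresponds to the affine line bundle $p:C_w\to C_{w'}$, $nwB^+\mapsto nw'B^+$. Each element below $w$ in the Bruhat order is $u$ or $us$, where $u\le w'$ and $us>u$. Fix such an element $u$.

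(i) A point and its image under $p$ lie in the same fiber of the $\mathbb P^1$-bundle on $G/B^+$ attached to $s$, and $X^u$ is a union of such fibers. Hence $C_w\cap X^u=p^{-1}(C_{w'}\cap X^u)$. Also, $p$ restricts to an isomorphism $\calR_{us,w}\to\calR_{u,w'}$ (cf.~\cite{Deo}). Testing at $t=1$ gives
\begin{equation}\label{contract}
J_{u,w}\cap\bA[w']=J_{us,w}\cap\bA[w']=J_{u,w'}.
\end{equation}
Moreover, $J_{u,w}=\bigoplus_nJ_{u,w'}x^n$. Indeed, the left side contains the right, and in each degree both are direct summands of the same finite rank.

(ii) At a point of $\calR_{us,w}$, write $n\dot w=n_-\dot u\dot s\,h\,n_+$, with $n_\pm\in N^\pm$ and $h\in T$. Since $us\alpha_i<0$, we may assume that $\dot sn_+\dot s^{-1}\in N^+$. Then $n\dot w'\in N^-\dot u(\dot sh\dot s^{-1})N^+$. So $d^{u,w'}_\lambda\circ p=\pm h^{s\lambda}=\pm d^{us,w}_{s\lambda}$ on $\calR_{us,w}$.

(iii) For $j\ne i$ we have $d^{u,w}_{\omega_j}=d^{u,w'}_{\omega_j}$, since $w\omega_j=w'\omega_j$. Set $d=d^{u,w}_{\omega_i}$ and $d'=d^{u,w'}_{\omega_i}$. The root subgroup of $\beta$ moves $\eta_{w\omega_i}$ along the line $\eta_{w\omega_i}+k\eta_{w'\omega_i}$. Hence, at $t=1$, the function $d$ is linear in $x$ with leading coefficient $d'$. By (\ref{cell}ii), it follows that $d\in[d'x]+\bA[w']$.
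\end{note}

\begin{prop}\label{cellstrat}
For all $u\le w$, each fiber of $\bA_{u,w}$ is a domain whose semicentral elements are scalar multiples of shifts. Hence $\bA[w]$ is stratified.
\end{prop}

\begin{proof}
We use induction on the length of $w$, the case $w=1$ being trivial. With the notation of (\ref{geometry}), we must treat the pairs $(us,w)$ and $(u,w)$.

By (\ref{contract}), $\bA[w']/J_{u,w'}$ is a based subalgebra of $\bA_{us,w}$. By (\ref{geometry}ii), tested at $t=1$, its shift $d^{u,w'}_\lambda$ equals the invertible shift $d^{us,w}_{s\lambda}$. So we obtain a homomorphism $\bA_{u,w'}\to\bA_{us,w}$ sending basis elements to basis elements. It is an isomorphism at $t=1$, by (\ref{geometry}i), and hence it is an isomorphism of based algebras. This settles the pair $(us,w)$.

For the pair $(u,w)$, set
\[ \bC'=\bA[w']/J_{u,w'},\qquad\bC=\bA[w]/J_{u,w}=\bC'[x;\sigma,\delta],\qquad\bM=\bA_{u,w'}[x;\sigma,\delta]. \]
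Fix either the quantum or the classical fiber, and denote the corresponding fibers of $\bA_{u,w}$ and $\bA_{u,w'}$ by $S$ and $S'$.

\emph{Step 1. Reduction to $S'$.} By (\ref{geometry}iii), $d$ is linear in $x$, and its leading coefficient is invertible in $\bA_{u,w'}$. Also, $d$ commutes up to powers of $t$ with all homogeneous elements of $\bM$. So $\bM[d^{-1}]$ is a skew Laurent extension of $\bA_{u,w'}$ in the variable $d$. Its fiber $\bigoplus_{n\in\Z}S'd^n$ is a domain containing $S$.

Let $\zeta\in S$ be semicentral, with character $\theta$. It remains semicentral in the larger algebra, which is generated by $S$ and the inverse of $d'$. It is a unit by Lemma \ref{simple}, so it lies in $S'd^n$ for some $n$. Multiplying by the shift $d^{-n}$, we may assume that $\zeta\in S'$. By induction, we may then assume that $\zeta$ is the image of a shift $z$ of $\bA_{u,w'}$.

\emph{Step 2. Clearing denominators.} Let $N$ and $N'$ be the fibers of the localizations of $\bC$ and $\bC'$ at the elements $d^{u,w}_{\omega_j}$, $j\ne i$. Then $N=\bigoplus_nN'x^n$. Because $\zeta$ is semicentral,
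\[ I=\{a\in N\mid\zeta a\in N\} \]
is a graded ideal of $N$ (a Poisson ideal in the classical case). It contains a power of $d'$.

Suppose that $I\ne N$. By (S1), a prime minimal over $I$ comes from an ideal $J_{u'',w}$ with $u''\ge u$, which contains no $d^{u,w}_{\omega_j}$ with $j\ne i$. Now $d^{u,w}_{\omega_j}$ vanishes on $X^{u''}$ unless $u''\omega_j=u\omega_j$. Hence $u''\in\{u,us\}$. But by (\ref{contract}), neither $J_{u,w}$ nor $J_{us,w}$ contains a power of $d'$, a contradiction.

Thus $\zeta\in N\cap S'=N'$. The algebra $N'$ is spanned by a subset of the basis of $\bA_{u,w'}$, and so $z$ belongs to that subset. After multiplying by shifts $d^{u,w}_{\omega_j}$ with $j\ne i$, we may assume that $z\in\bC'$. Then $z$ is a shift of $\bC'$. It remains to prove that $z$ is a shift of $\bC$.

\emph{Step 3. Commutation over $\calA$.} Let $a$ be either $d$ or a basis element of $\bA_{u,w'}$. Then $za=t^{2m}az$ for an integer $m$. Specializing gives $\theta(|a|)=\tau^{2m}$ in the quantum case, and $\theta(|a|)=2m$ in the classical case. These elements $a$ generate $\bM$, and $\tau$ is not a root of unity. So there is a homomorphism $\chi:X(\bC)\to\Z$, extending $\chi_z$, such that
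\[ za=t^{2\chi(|a|)}az\qquad\text{for all homogeneous }a\in\bC. \]
Taking $a=x$ and comparing leading coefficients gives $\chi(\beta)=-(\beta,|z|)$.

\emph{Step 4. The basis is preserved.} Define an $\calA$-linear operator $\psi$ on $\bC$ by $\psi(a)=t^{-\chi(|a|)}za$. By Step 3, $\psi$ commutes with $\iota$, and
\[ \psi[b'x^n]=[(z\star b')x^n] \]
for all basis elements $b'$ of $\bC'$. Let $\calL$ be the $\Z[t^{-1}]$-span of the basis of $\bC$. By (\ref{cell}ii) and (\ref{geometry}i), the $[b'x^n]$ form a second basis of $\calL$, congruent to the first modulo $t^{-1}\calL$. In particular, $\psi(\calL)\subseteq\calL$. If $b$ is the basis element congruent to $[b'x^n]$, then $\psi(b)$ is $\iota$-fixed and congruent to $[(z\star b')x^n]$. An $\iota$-fixed element of $t^{-1}\calL$ is zero, so $\psi(b)$ is the basis element congruent to $[(z\star b')x^n]$. Hence $\psi$ maps the basis of $\bC$ injectively into itself. Thus $z$ is a shift of $\bC$, and therefore of $\bA_{u,w}$.
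\end{proof}

\begin{thm}\label{cellthm}
Let $w\in W$, let $A$ be the twist by $c$ of the quantum Schubert cell algebra of $w$ as in {\rm(\ref{setup})}, and let $R=\calO(C_w)$ be its semiclassical limit {\rm(\ref{AR})}. Let $\Phi:A\to R$ match the rescaled dual canonical bases. Then $P\mapsto\Phi^{-1}(P)$ gives $T$-equivariant homeomorphisms
\[ \pspec R\longrightarrow\spec A,\qquad\sympcore C_w\cong\pprim R\longrightarrow\prim A. \]
\end{thm}

\begin{proof}
By (\ref{cell}ii), $A$ is an iterated skew polynomial algebra whose automorphisms rescale the variables. So it satisfies the Nullstellensatz \cite[II.7]{BG1}. Apply Proposition \ref{cellstrat}, Theorem \ref{mainthm} and Corollary \ref{maincor}.
\end{proof}

\begin{exam}
(i) Take $G=SL_{m+n}$, and let $w$ be the $m$th power of the cycle $(1\,2\,\cdots\,m{+}n)$. The quantum Schubert cell algebra of $w$ is the algebra of $m\times n$ quantum matrices \cite[\S4]{Yak1}, and its twists include the multiparameter quantum matrix algebras of \cite{AST}. Theorem \ref{cellthm} thus proves Goodearl's conjecture for these algebras. When $m=n$, the quantum determinant is a scalar multiple of a basis element. So the homeomorphisms restrict to the open sets of primes not containing it, which proves the conjecture for quantum $GL_n$.

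(ii) Take $G=SL_{2n}$ and $w=s_1s_3\cdots s_{2n-1}$. Then $\bA[w]=\calA[x_1,\dots,x_n]$, and $\calB[w]$ consists of the monomials. The twists are the multiparameter quantum affine $n$-spaces, and $\tau$ may be chosen multiplicatively independent of $\im c$. In this case Theorem \ref{cellthm} is \cite[Theorem 3.6]{GL2}.

(iii) Torsionfreeness cannot simply be dropped. Let $A$ be the quantum plane at a root of unity of order $\ell>1$. The stabilizer in $(\ktimes)^2$ of the primitive ideal $\langle x_1^\ell-1,x_2^\ell-1\rangle$ has order $\ell^2$. Every invariant Poisson bracket on $k[x_1,x_2]$ has the form $\{x_1,x_2\}=ax_1x_2$ with $a\in k$, and its Poisson primitive ideals have connected stabilizers. So there is no equivariant bijection $\pprim R\to\prim A$.
\end{exam}

\end{document}
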